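\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\h}{\mathbb{H}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Hidden Symmetries of Alternating Knot Complements]{Hidden Symmetries and Commensurability of Alternating Knot Complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hyperbolic alternating knots with hidden symmetries lie in finitely many commensurability classes. Consequently, an alternating knot complement has no hidden symmetries once it contains a sufficiently short geodesic or its trace field has sufficiently large degree. It also follows that the Reid--Walsh conjecture holds in all but finitely many of the commensurability classes that contain an alternating knot. The proof lowers the cone orders at a rigid cusp and applies the orbifold theorem. This either produces a CAT(0) space that is incompatible with an alternating diagram, or leaves explicit families of orbifolds, which we treat using checkerboard surfaces and horoball packings.
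\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Finite volume hyperbolic $3$-orbifolds are \textit{commensurable} when they have isometric finite covers. The commensurability class of $M=\h^3/\Gamma$ is governed by the \textit{commensurator} $C^+(\Gamma)$, the group of orientation-preserving isometries $g$ for which $\Gamma\cap g\Gamma g^{-1}$ has finite index in $\Gamma$. We say that $M$ has \textit{hidden symmetries} if $\Gamma$ is not normal in $C^+(\Gamma)$. For knots in $\s^3$, hidden symmetries are the main obstacle to understanding commensurability. Reid--Walsh \cite{ReWa} conjectured that a commensurability class contains at most three knot complements, and Boileau--Boyer--Cebanu--Walsh \cite{BBCW1} proved this for knots without hidden symmetries.

Neumann--Reid \cite{NeRe} asked whether any knots have hidden symmetries besides the figure-eight knot and the two dodecahedral knots of Aitchison--Rubinstein \cite{AiRu}. All three of these knots are alternating. DeBlois--Gharagozlou--Hoffman \cite{DGH} recently found further examples. Their complements contain closed embedded totally geodesic surfaces, so by \cite{Men} they are not alternating.

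Hidden symmetries have been ruled out in several special families. These include non-arithmetic $2$-bridge knots \cite{ReWa}, non-arithmetic $2$-bridge links by the work of Millichap--Worden \cite{MiWo}, the $(-2,3,n)$ pretzel knots \cite{MaMa}, and various knots obtained by long Dehn fillings \cite{CDM,CDHMMW,HMW}. The closest result for general alternating knots is in \cite{BBCW2}: if an alternating knot complement covers a reflection orbifold, then it is one of the three classical examples. Here we prove a theorem about all alternating knots.

\begin{thm}
\label{thm:main}
Only finitely many commensurability classes contain the complement of a hyperbolic alternating knot with hidden symmetries.
\end{thm}

There are at least two such classes, and one expects exactly two. Our proof does not establish this, and it does not bound the number of knots in an exceptional class. The orbifolds that remain are listed in Section \ref{sec:comm}.

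A non-arithmetic knot complement with hidden symmetries covers an orbifold $\cO$ with a rigid cusp. We lower the cone orders at this cusp until it becomes a vertex, obtaining a closed orbifold $\cO'$. If $\cO'$ is hyperbolic or Euclidean, its metric lifts to a CAT(0) metric on $\h^3$ with the parabolic points added. In this metric, the parabolic point of each over-strand is the midpoint of those of the two under-strands. That cannot happen in an alternating diagram, where every arc is an over-strand. With finitely many exceptions, the only other possibility is that $\cO'$ is a cyclic sum of rational tangles. For these orbifolds we use combinatorial Gauss--Bonnet arguments, together with a limiting argument for two one-parameter families.

Theorem \ref{thm:main} gives the following uniform criteria.

\begin{cor}
\label{cor:main1}
There are constants $\epsilon>0$ and $d$ with the following property. Let $M$ be a hyperbolic alternating knot complement. If $M$ has a closed geodesic of length less than $\epsilon$, or if its invariant trace field has degree greater than $d$, then $M$ has no hidden symmetries.
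\end{cor}

\begin{cor}
\label{cor:main2}
Outside finitely many commensurability classes, a hyperbolic alternating knot complement $M$ is commensurable with at most two other knot complements, and every covering of an orientable orbifold by $M$ is regular.
\end{cor}

Several of our tools have antecedents. The farthest point argument is the one behind Bowditch's diffuse groups \cite{Bow}. Nonpositively curved branched covers were studied by Charney--Davis \cite{ChDa}. Our horoball arguments follow the methods of Adams \cite{Ad}. The treatment of surfaces is in the spirit of Hatcher--Oertel \cite{HaOe} and of the small cancellation arguments of Lee--Sakuma \cite{LeSa}.

Section \ref{sec:background} collects the facts we need about alternating knots. Section \ref{sec:relabel} studies $\cO'$, and Section \ref{sec:cusp} determines the pattern of largest horoballs. Sections \ref{sec:three} and \ref{sec:two} treat sums of rational tangles. Section \ref{sec:comm} completes the proofs.

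\section{Background on alternating knots}
\label{sec:background}

Throughout, $K$ is a hyperbolic alternating knot and $M=\s^3\setminus K=\h^3/\Gamma_K$.

\subsection{Horoballs}
Let $\cH$ be the set of horoballs covering the maximal cusp of $M$. Each $A\in\cH$ is fixed by a unique positively oriented meridian $\mu_A\in\Gamma_K$. Let $\ell$ be its translation length on $\partial A$. For $A\ne B$ put $L(A,B)=e^{d(A,B)/2}\geq1$, and put $L(A,A)=0$.

The \textit{view from $A$} is an upper half-space model in which $\partial A$ has height $1$. Any other $B\in\cH$ then has a center $z_B\in\C$ and diameter $L(A,B)^{-2}$, and
\begin{equation}
\label{eq:dist}
L(B,C)=|z_B-z_C|\,L(A,B)\,L(A,C).
\end{equation}
We call $B$ \textit{full-sized} if it is tangent to $A$.

Put $\xi_A=(1,0)$ and $\xi_B=L(A,B)(z_B,1)$. Up to unit scalars these vectors are $\mathrm{SL}_2(\C)$-equivariant, and $L(B,C)=|\det(\xi_B,\xi_C)|$. Fix a point $o=(z,t)\in\h^3$ and let $f(B)=e^{d(o,B)/2}$, using signed distance. Then $f(B)$ is the norm of $\xi_B$ for the Hermitian form $(|u-zv|^2+t^2|v|^2)/t$. Hence $f(B)\le f(A)$ exactly when $o$ lies in the half-ball over the closed disk $\D(z_B,1/L(A,B))$. We call this the \textit{disk of $B$}. Applying the triangle inequality to the independent vectors $\xi_{\mu_AB}$ and $\xi_B$, whose difference is a multiple of $\xi_A$, gives
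\begin{equation}
\label{eq:convex}
\ell\,L(A,B)\,f(A)<f(B)+f(\mu_AB).
\end{equation}

\subsection{Diagrams}
Fix a reduced alternating diagram of $K$ with $n$ crossings. It is prime. Distinct arcs of the diagram can be distinguished by Fox colorings \cite{BGMMP}, so they have distinct Wirtinger generators. We identify each arc with the horoball fixed by its generator. Every arc $A$ is the over-strand of exactly one crossing, and the under-strands there are $B$ and $\mu_AB$ for some $B\neq A$.

If each of two arcs ends at the crossing of the other, then these crossings are the corners of a bigon, because the diagram is prime. A \textit{twist region} is a maximal chain of $k\geq1$ crossings joined by bigons. It involves arcs $A_0,\dots,A_{k+1}$, where $A_j$ has under-strands $A_{j\pm1}$ for $1\le j\le k$. Its crossings all have the same handedness, so the corresponding vectors can be chosen to satisfy
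\begin{equation}
\label{eq:helix}
\xi_{j+1}=\lambda\xi_j-\xi_{j-1},\qquad |\lambda|=\ell\,L(A_0,A_1).
\end{equation}
This recursion defines $A_j\in\cH$ for all $j\in\Z$, with $A_{j+1}=\mu_{A_j}^{\pm1}A_{j-1}$. The shift $A_j\mapsto A_{j+2}$ is induced by an element of $\Gamma_K$.

The two checkerboard surfaces are $\pi_1$-injective \cite{Au,MeTh}. They have negative Euler characteristics, with sum $2-n$, and their boundary slopes differ by $2n$. For a checkerboard surface $S$, orient $\partial S$ along $K$ and let $\tau$ and $\mu$ be the complex translations of $\partial S$ and of the meridian. Put $\varphi(S)=\re(\tau/\mu)$.

\begin{lemma}
\label{lem:alt}
\textup{(a)} We have $\ell<2$.

\textup{(b)} There is no injection of $\cH$ into a \textup{CAT(0)} space under which $A$ is the midpoint of $B$ and $\mu_AB$ for all $A\neq B$.

\textup{(c)} One of the checkerboard surfaces satisfies $|\varphi(S)|+2\chi(S)>0$.
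\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:convex} to the arc maximizing $f$. For (b), take the arc farthest from some point, and use strict convexity of the squared distance. For (c), the sum of the two quantities is at least $2n+2(2-n)=4$.
\end{proof}

Part (a) may be compared with the bound $\ell<3$ obtained from pleated checkerboard surfaces in \cite{ACFGK}.

\subsection{Rigid cusps}
From now on, $K$ has hidden symmetries and is not the figure-eight knot. Then $\Gamma_K$ is non-arithmetic \cite{Re}. By \cite[Proposition 9.1]{NeRe}, $M$ covers an orientable orbifold $\cO=\h^3/\Gamma$ with cusp $S^2(3,3,3)$, $S^2(2,3,6)$, or $S^2(2,4,4)$. Since $K$ is alternating, any such $\cO$ is \textit{small}: every closed orientable incompressible $2$-suborbifold is parallel to the cusp \cite[Proposition 3.2]{BBCW2}.

Let $P\subset\Gamma$ be a cusp group and $\Lambda$ its translation subgroup. We have $\Gamma=\Gamma_KP$, and $\Gamma_K$ is generated by meridians, so $P$ normally generates $\Gamma$. Adding a point $\kappa$ at the cusp therefore turns the underlying space of $\cO$ into a closed simply connected manifold, which is $\s^3$. The singular set becomes a trivalent graph whose edges are labeled by their cone orders. We call the edges at $\kappa$ the \textit{legs}.

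\begin{lemma}
\label{lem:cycle}
The singular set has no circle components, and every cycle of edges with even labels passes through $\kappa$.
\end{lemma}

\begin{proof}
Otherwise, linking number with the circle or cycle would give a nontrivial cyclic quotient of $\Gamma$ in which $P$ dies.
\end{proof}

\section{Rigid cusps and nonpositive curvature}
\label{sec:relabel}

Define a closed orbifold $\cO'$, with the same singular graph in $\s^3$, by changing the labels of the legs as follows:
\[
(3,3,3)\mapsto(2,2,2),\qquad (2,3,6)\mapsto(2,2,4),\qquad (2,4,4)\mapsto(2,2,2).
\]

\begin{prop}
\label{prop:cat}
The orbifold $\cO'$ is spherical or Seifert fibered.
\end{prop}

\begin{proof}
Since $\cO$ is hyperbolic and small, a sphere meeting the singular graph in at most three points bounds a ball that meets the graph in the empty set, an unknotted arc, or the cone on three points. Thus $\cO'$ is irreducible and contains no Euclidean turnover. Compressibility of a torus or of a sphere with four cone points does not depend on the labels, so $\cO'$ is atoroidal. By the orbifold theorem \cite{BLP}, it is hyperbolic, Euclidean, spherical, or Seifert fibered.

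Suppose that $\cO'$ is hyperbolic or Euclidean. Triangulate it by geodesic simplices so that the singular graph is a subcomplex. Lift these simplices to the space $X$ obtained from $\h^3$ by adding the parabolic points of $\Gamma$. This is a simply connected complex with finitely many shapes of cells. It is CAT(0) provided that its links are CAT(1) \cite[II.5]{BrHa}. Away from the relabeled legs the links are round spheres. Along these legs the cone angle is $3\pi$ or $4\pi$. It remains to check their endpoints.

Suppose a vertex $(k,2,m)$ becomes $(2,2,m)$, where $k\in\{3,4\}$. Its link is built from the $1$-skeleton of the regular spherical tiling by $m$-gons with $k$ at a vertex. Each edge has length $2\pi/m$, and each face is filled by a hemisphere. The graph has girth $2\pi$, so the link is CAT(1) by the gluing theorem \cite[II.11]{BrHa}. If $(6,2,2)$ becomes $(4,2,2)$, the link is the suspension of a circle of length $3\pi$. If $(3,3,2)$ becomes $(2,2,2)$, the link is the barycentric subdivision of the boundary of a tetrahedron, made of all-right spherical triangles. This is a flag complex, so it is CAT(1).

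The link of a parabolic point is also an all-right flag complex. It is the $(2,4,4)$ triangulation of the plane in the case of that cusp, and the $(3,3,3)$ triangulation in the other two cases. Thus $X$ is CAT(0).

The vertices of this last link have a $3$-coloring that is preserved by the meridian $\mu$, and $\mu$ fixes no vertex. For each color, form a tree with one ray for each vertex of that color. The Euclidean cone on the link maps to the product of the three trees, isometrically on each octant. If $y$ is at distance $1$ from the apex, then $y$ and $\mu y$ have the same three coordinates, but on different rays. Their images are at distance $2$. Hence $\mu$ moves each point of the link by at least $\pi$.

So the geodesics in $X$ from $A$ to $B$ and to $\mu_AB$ have equal length and make an angle $\pi$. This contradicts Lemma \ref{lem:alt}(b).
\end{proof}

Only finitely many closed orientable spherical $3$-orbifolds are not Seifert fibered \cite{Du2}. So suppose that $\cO'$ is Seifert fibered. It has underlying space $\s^3$, and its singular set has a vertex and no circle components. By \cite{BoSi,Du1}, its base is a disk with mirror boundary and no interior cone points, and $\cO'$ has the following description.

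There is a regular fiber $c$ bounding disks $D_1,\dots,D_N$, each with two cone points, that cut $\cO'$ into balls $T_1,\dots,T_N$. The singular set in $T_j$ consists of a rational tangle of slope $s_j=\beta_j/\alpha_j$, with strands labeled $2$, and the core arc joining the two strands. This arc is called a \textit{strut} and has a label $m_j\geq1$; it is absent when $m_j=1$. The corners of the base have orders $a_j=\alpha_jm_j\geq2$. The strands form a Montesinos link $J$. We put $e=\sum s_j$.

\begin{lemma}
\label{lem:theta}
Suppose $\cO'$ is Seifert fibered. Then $J$ is a knot, and exactly one strut has an even label. Moreover, $M$ covers an orientable orbifold with cusp $S^2(3,3,3)$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the union of $J$ and the even struts. It has a trivalent vertex at $\kappa$. By Lemma \ref{lem:cycle}, removing the legs leaves a forest, so $\Theta$ has first Betti number at most $2$. Hence $\Theta$ is connected and contains only one strut, which joins $\kappa$ to a vertex $\kappa^*$. There is no loop at $\kappa^*$, again by Lemma \ref{lem:cycle}. So $\Theta$ is a theta graph and $J$ is a knot.

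If the cusp is $S^2(2,3,6)$, consider the cycle in $\Theta$ through the legs labeled $2$ and $6$. Linking number with it gives a map $\Gamma\to\Z/2$ that kills $\Lambda$, and hence kills $\Gamma_K$. The kernel has cusp $S^2(3,3,3)$.

If the cusp is $S^2(2,4,4)$, use the cycle through the two legs labeled $4$. The kernel $\Gamma_2$ contains $\Gamma_K$ and has cusp $S^2(2,2,2,2)$. Its cusp group $P_2$ normalizes $\langle\mu\rangle$, so $\Gamma_K$ is the normal closure of $\mu$ in $\Gamma_2$. Now $\Gamma_2/\Gamma_K$ is a quotient of $P_2$, so it has an abelian subgroup of index at most $2$. Thus $\Gamma_2$ contains no $A_4$, and $\cO$ has no $(2,3,4)$ vertex. Both legs labeled $4$ must then end at $(2,2,4)$ vertices, and therefore at $\kappa^*$. This is impossible.
\end{proof}

The last assertion of the lemma is stated for all knots with hidden symmetries in \cite{Ho}; we use only the case just proved. Proposition \ref{prop:cat} applies again to the orbifold it provides. \textit{Until Section \ref{sec:comm}, we assume that $\cO$ has cusp $S^2(3,3,3)$ and that $\cO'$ is Seifert fibered.} We number the balls so that $\kappa\in T_1$.

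\section{Horoball patterns at the cusp}
\label{sec:cusp}

Let $F\subset\C$ be the set of centers of full-sized horoballs. It looks the same in the view from every horoball.

\begin{prop}
\label{prop:cusp}
The set $F$ is a single $\Lambda$-orbit of rotation centers of $P$, the meridian is a shortest vector of $\Lambda$, and $\ell>1$. In particular, one leg of $\cO$ ends at a $(2,2,3)$ vertex.
\end{prop}

\begin{proof}
We make two observations.

(i) Suppose two points of $F$ are at distance $h>1$. View one of the two horoballs from the other. By \eqref{eq:dist}, it has diameter $h^{-2}$ and its center is at distance exactly $1/h$ from $F$. So the covering radius of $F$ is at least $1/h$.

(ii) The set $F$ is not the vertex set of the regular triangular or hexagonal tiling of side $1$. Otherwise we may assume $F\subset\Z[\omega]$, where $\omega=e^{2\pi i/3}$. An element of $\Gamma$ taking a full-sized ball to the ball at $\infty$ has the form $z\mapsto z_0+u/(z-z_1)$, with $z_0,z_1\in F$ and $|u|=1$. It sends the neighbors of $z_1$ into $F$, so $u\in\Z[\omega]$. These elements and $P$ generate a subgroup of $\mathrm{PGL}_2(\Z[\omega])$. It has finite covolume, because the unit disks about $F$ cover $\C$. This makes $\Gamma$ arithmetic, a contradiction.

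Let $\ell_0\le\ell<2$ be the length of a shortest vector of $\Lambda$. A fundamental domain for $\Lambda$ has area less than $2\sqrt3$. Points of $F$ are at least $1$ apart, so $F$ has at most three $\Lambda$-orbits. The rotation centers form a triangular lattice of side $s=\ell_0/\sqrt3<2/\sqrt3$.

\textbf{Case 1: $F$ is the $P$-orbit of a point $p$ that is not a rotation center.} Let $z_1,z_2,z_3$ be the vertices of a lattice triangle containing $p$. Put $h_i=\sqrt3\,|p-z_i|$, numbered so that $1\le h_1\le h_2\le h_3$. Then $F$ is the vertex set of the tiling from Napoleon's theorem. Its tiles are equilateral triangles of side $h_i$ about the rotation centers, and triangles with sides $h_1,h_2,h_3$. In the latter, the angle opposite $h_k$ is $\theta_k=\angle z_ipz_j-60^\circ$. In particular $60^\circ\le\theta_3\le120^\circ$, so every tile has circumradius at most $h_3/\sqrt3$. The law of cosines gives
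\[
\ell_0^2-h_k^2=2h_ih_j\sin(\theta_k+30^\circ).
\]
Taking $k=3$ gives $h_3<\sqrt3$. So the circumradii are less than $h_1$, and $30^\circ<\theta_1\le60^\circ$. Taking $k=1$ now gives $h_2h_3<\sqrt3$. The covering radius of $F$ is thus less than $1/h_2$. By (i), $h_1=h_2=1$, and then $h_3>1$ by (ii).

Each point of $F\setminus(p+\Lambda)$ is obtained by rotating $p$ about a center $z$, and is at distance $\sqrt3\,|p-z|$ from $p$. All centers other than $z_1,z_2$ are at least as far from $p$ as $z_3$ is. So exactly four horoballs are tangent both to the ball $A$ at $\infty$ and to the ball $B$ at $p$. With $A$ and $B$ they span two regular ideal tetrahedra, lying over $z_1$ and $z_2$. The gaps between these tetrahedra around the edge $AB$ are $\theta_3<120^\circ$ and $240^\circ-\theta_3$.

Since $P$ is transitive on $F$, some involution in $\Gamma$ exchanges $A$ and $B$. The gaps are unequal, so it exchanges the tetrahedra. Each tetrahedron is therefore preserved by rotations of order $3$ about two different vertices, and its stabilizer is transitive on its vertices. Hence an element of $P$ takes one tetrahedron to the other. But $z_1$ and $z_2$ are not $P$-equivalent.

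\textbf{Case 2: $F$ consists of rotation centers.} If $F$ has two or three $\Lambda$-orbits, then $s>1$ by (ii). With three orbits the covering radius is $s/\sqrt3<1/s$, contradicting (i). With two orbits, $F$ is the vertex set of a hexagonal tiling. The horoball $C$ given by (i) is not at the center of a hexagon, but it is within
\[
\tfrac{\sqrt3}{2}s-\sqrt{s^{-2}-s^2/4}<0.36
\]
of one. If $\rho$ is the rotation about that center, then $0<L(C,\rho C)<0.36\sqrt3\,s^2<1$, which is impossible.

So $F$ is one orbit. By (ii) we have $\ell_0>1$, and by (i) we have $\ell_0/\sqrt3\geq1/\ell_0$. Thus $\sqrt3\,\ell_0>2$, and $\ell=\ell_0$. Finally, $\Gamma$ is transitive on ordered pairs of tangent horoballs. So a point of tangency has dihedral stabilizer of order $6$, and it is the end of a leg.
\end{proof}

We call the geodesics joining tangent horoballs \textit{short arcs}. The $(2,2,3)$ vertex of Proposition \ref{prop:cusp} becomes a $(2,2,2)$ vertex in $\cO'$, so it is $\kappa^*$. Hence the even strut is the only leg ending at $\kappa^*$, and it is covered by the short arcs. The other two legs end at distinct vertices on odd struts. These vertices have type $(2,3,m)$ in $\cO$, with $m\in\{3,5\}$. In particular, $N\geq2$.

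\section{Orbifolds with at least three tangles}
\label{sec:three}

\begin{thm}
\label{thm:three}
If $N\geq3$, then $N=3$, the corner orders are $2,3,3$ or $2,3,5$, and $|e|\le6$.
\end{thm}

We first set up the flat geometry used in the proof. Give $\partial T_j$ its pillowcase metric, in which $c$ is vertical. The two cone points of each disk $D_i$ are joined by a vertical segment of length $1$, and the two such segments in $\partial T_j$ are at distance $1$. The preimage of $\partial T_j$ in $M$ is a flat surface $\Sigma_j$. It has cone angle $3\pi$ over the points labeled $3$ in $\cO$ and is smooth elsewhere. The preimage of the vertical segments cuts the universal cover of each component into vertical \textit{strips}. Between the strips lie vertical \textit{trees}. A tree is a line if both labels on $D_i$ are $2$. Otherwise it is trivalent, with edges of length $1$ or $2$.

Call the direction of slope $s_j$ \textit{level}. Let $E_j\subset T_j$ be the disk with level boundary that separates the two strands and crosses the core arc once. The lifts of $E_j$ cut the preimage of $T_j$ into \textit{cells}. One cell is a cusp neighborhood and the others are balls. The part of $\Sigma_j$ in a cell retracts to a graph of level segments, whose \textit{faces} correspond to the lifts of $E_j$. Give each level crossing of a strip the \textit{weight} $1/a_j$. The graphs are as follows, where we pass to the universal cover for the cusp cell.

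\begin{center}
\begin{tabular}{l|l}
The cell lies over & Its graph\\ \hline
a strand labeled $2$, or a vertex $(2,2,m)$ & a circle of weight at least $2$\\
a strand labeled $3$ & a theta graph, edges of weight $1$\\
a vertex $(2,3,3)$ & a tetrahedron, edges of weight $2/3$\\
a vertex $(2,3,5)$ & a dodecahedron, edges of weight $2/5$\\
the cusp & the hexagonal tiling, edges of weight $1/2$
\end{tabular}
\end{center}

We read off three facts.
\begin{itemize}
\item[(W1)] A nontrivial reduced loop has weight at least $2$.
\item[(W2)] A reduced path that starts and ends on a face, but does not stay on it, has weight at least $1$.
\item[(W3)] In the cusp cell, suppose a path of weight $W$ joins the faces centered at $z,z'\in F$. Then $|\re((z'-z)/\mu)|\le 1+W$.
\end{itemize}
Fact (W3) holds because $\mu$ is a shortest vector of $\Lambda$. After dividing by $\mu$, every edge of a hexagon and every segment from its center to a vertex has real part $0$ or $\pm\frac12$.

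Let $S$ be a checkerboard surface. Homotope it, relative to its boundary, to be transverse to the preimages of $c$ and of the $D_j$, with as few intersections with the preimage of $c$ as possible. Then $S$ is cut into \textit{regions} by an $N$-valent graph and some circles. Since $S$ is $\pi_1$-injective and $M$ is aspherical, we may assume that each circle is essential in its lift of $D_j$. No edge can be homotoped within its lift of $D_j$ into the boundary, since we could then cancel its two endpoints.

Each boundary curve of a region over $T_j$, other than $\partial S$, is therefore essential in $\Sigma_j$. A geodesic representative crosses the same strips, one for each corner of the region. If this geodesic is level, we choose it in the graph of a cell. Give a corner weight $1/a_j$ if the geodesic crosses its strip in the level direction, and weight $0$ otherwise.

\begin{lemma}
\label{lem:weight}
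If the graph has $V$ vertices, then the total weight of the corners is at least $(N-2)V+2\chi(S)+|\varphi(S)|$.
\end{lemma}

\begin{proof}
The sum of $2\chi(R)$ over all regions $R$ is $(N-2)V+2\chi(S)$. Homotope each region within the preimage of $T_j$ so that its boundary curves on $\Sigma_j$ are the chosen geodesics. Make it transverse to the lifts of $E_j$. A circle of intersection bounds a disk in $S$. By minimality this disk lies in the region, so the circle can be removed. The remaining arcs cut the regions into pieces $Z$. If $k(Z)$ sides of $Z$ are such arcs, then
\[
\sum_R2\chi(R)=\sum_Z\bigl(2\chi(Z)-k(Z)\bigr).
\]

Let $W(Z)$ be the weight of the part of $\partial Z$ that runs along the graph of its cell. We claim that $W(Z)\geq2\chi(Z)-k(Z)$. Only disks with $k(Z)\le1$ need attention. For $k(Z)=0$, use (W1). For $k(Z)=1$, a geodesic leaves the core of a flat cylinder and returns to it within one cell. It cannot stay in the cylinder, so (W2) applies.

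Now consider the piece $Z_0$ containing $\partial S$. It maps to the cusp cell, so the image of $\pi_1(Z_0)$ in $\pi_1(S)$ is abelian. This image is generated by $\partial S$, and hence $Z_0$ is orientable. So $\partial S$ is homologous in the cusp cell to the rest of $\partial Z_0$. By (W3) we have $|\varphi(S)|\le k(Z_0)+W(Z_0)$. Since $\chi(Z_0)\le0$, the claim holds for $Z_0$ with $|\varphi(S)|$ added to the right side. Summing over the pieces proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Choose $S$ as in Lemma \ref{lem:alt}(c). By Lemma \ref{lem:weight}, the total weight exceeds $(N-2)V$. Thus $\sum1/a_j>N-2$. So $N=3$ and some $a_j$ equals $2$.

We have $a_1=2\alpha_1$, and $a_j\equiv\alpha_j \pmod 2$ for $j>1$. At most one $\alpha_j$ is even, because $J$ is a knot. If $a_1>2$, then another $\alpha_j$ equals $2$. In that case $a_1\geq6$ and the third order is odd, contradicting $\sum1/a_j>1$. Hence $\alpha_1=1$. Each disk bounding $T_1$ then meets one leg and one edge coming from $\kappa^*$.

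Suppose $a_j$ is even for some $j>1$. The third order is odd, so $a_j\in\{2,4\}$. Then $T_j$ has no strut, and each of its strands returns to the disk where it started. A second leg would end at $\kappa^*$, which is impossible. So the orders are $2,3,3$ or $2,3,5$.

Suppose $|e|>6$. An edge of our graph passes from one strip to another through a vertical tree. The geodesics for the two adjacent regions make the same passage. A geodesic that has just crossed a strip cannot continue along the boundary of that strip. So if the tree is trivalent, both geodesics leave the first strip along the edge it shares with the second, or else at its vertex nearest the second. Their heights there differ by at most $2$.

A level crossing in $\Sigma_j$ changes height by $s_j$. If all the trees are trivalent and all three corners at a vertex are level, then going once around the vertex gives $|e|\le6$. So in this case every vertex has weight at most $\frac12+\frac13<1$.

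Otherwise, the disk between $T_2$ and $T_3$ has both labels $2$. The edges over this disk match the vertices in pairs, and geodesics pass straight through the corresponding lines. If all six corners of a pair are level, then going around the pair gives $2|e|\le8$. So each pair has weight at most $2\sum1/a_j-\min_j(1/a_j)\le2$.

In both cases the total weight is at most $V$, a contradiction.
\end{proof}

\section{Orbifolds with two tangles}
\label{sec:two}

Now let $N=2$, so that $J$ is a $2$-bridge or trivial knot. The strut of $T_2$ has label $m\in\{3,5\}$, and a leg ends at each of its endpoints. The curves $\partial E_1$ and $\partial E_2$ meet minimally in $2q$ points, where $q$ is odd. For each $q$ there are finitely many such orbifolds. Those with $q=1$ are the tetrahedral orbifolds covered by the figure-eight and dodecahedral knot complements.

Lifting this decomposition gives a handle structure on $M$. We start with a cusp neighborhood and attach $1$-handles along the short arcs. The $2$-handles are the lifts of $E_2$, which we call \textit{polygons}. The $3$-handles, or \textit{cells}, are centered over the two vertices $(2,3,m)$. This structure has the following features.
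\begin{itemize}
\item A polygon has $mq$ \textit{sides}, which run along short arcs. Between them are $mq$ \textit{corners}, which run in the cusp along edges of the triangular lattice $F$.
\item A cell is a tetrahedron if $m=3$ and a dodecahedron if $m=5$. Its faces are polygons, and each of its edges is divided into $q$ sides.
\item There are $6q$ sides around each short arc, which we space at unit intervals. At either end of the arc they form six \textit{blocks} of $q$ consecutive sides, one block for each lattice edge.
\item Fix a normal direction to a polygon. At each corner let $x\in\{\frac12,\frac32,\dots,q-\frac12\}$ be the distance to the end of the block in that direction. The corner is at a vertex of the adjacent cell exactly when $x=\frac12$.
\item The blocks at the two ends of a short arc are offset by a fixed amount $p$, where $0\le p<q$. So $x$ changes by $p$ modulo $q$ from each corner to the next. Since $\partial E_2$ is connected, $p$ is coprime to $q$.
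\end{itemize}

In $\h^3$, two cells share at most one face. Otherwise the rotations of two shared faces would generate a non-cyclic finite group fixing both centers. Also, adjacent cells lie over different vertices of $\cO$, so two neighbors of a cell are not adjacent.

Say that a side \textit{wraps} if $x+p>q$ at its initial corner. Call a corner \textit{meridional} if it is parallel to $\mu$.

\begin{lemma}
\label{lem:run}
If $2\le p\le q-2$, then a polygon has at most $(q+1)/2$ consecutive meridional corners.
\end{lemma}

\begin{proof}
Let $A_i$ be the successive horoballs of a lifted polygon. Let $\gamma_i\in\Gamma$ be the translation at $A_i$ taking $A_{i-1}$ to $A_{i+1}$, lifted to have trace $2$. The sides leaving a given block arrive in one of two adjacent blocks, according to whether they wrap. So $\tr(\gamma_i\gamma_{i+1})-2$ takes one value on wrapping sides and another on the rest, and the ratio of these values is $e^{\pm i\pi/3}$.

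Suppose the corners at $A_0,A_1,A_2$ are meridional. Then $\gamma_1\in\Gamma_K$, so $\gamma_1\gamma_0\gamma_1^{-1}=\gamma_2^{\pm1}$. The values on the two sides at $A_1$ agree up to sign, so both sides wrap or neither does. At most $(q-1)/2$ consecutive sides can be of the same kind.
\end{proof}

\subsection{The General Case}

\begin{thm}
\label{thm:general}
If $q\geq9$, then $p\equiv\pm1\pmod q$.
\end{thm}

\begin{proof}
Suppose that $q\geq9$ and $2\le p\le q-2$. We show that $|\varphi(S)|+2\chi(S)\le0$ for both checkerboard surfaces, contradicting Lemma \ref{lem:alt}(c).

\textbf{Step 1: Pictures.} Let $S'$ be a finite cover of $S$. Homotope $S'\to M$, relative to the boundary, off the cells and into transverse position with the other handles. The resulting \textit{picture} divides $S'$ into polygons, \textit{bands} that join their sides in pairs, and \textit{regions} that map to the cusp neighborhood. Closed bands can be removed, because $S$ is $\pi_1$-injective.

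Let $\nu$ be the infimum, over all covers and pictures, of the number of polygons divided by the degree. Fix $\delta>0$. Choose a picture with ratio less than $\nu+\delta$ that has the fewest polygons among pictures on its cover. Its regions are $\pi_1$-injective, so they are disks, annuli, or M\"obius bands. The regions containing $\partial S'$ are annuli, which we call \textit{collars}. No band joins two sides in the same position around a short arc, since the two polygons would cancel.

These properties persist in covers. By residual finiteness, we pass to a further cover into which every connected union of at most seven polygons in the universal cover embeds. Let $n'$ be its degree over $S$. Call such a union \textit{reducible} if a homotopy supported near it lowers the number of polygons. At most $\delta n'$ reducible unions can be disjoint. Call a polygon \textit{good} if it is not in or adjacent to a reducible union. All but $C\delta n'$ polygons are good, where $C$ depends only on $mq$.

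The \textit{width} of a band is the distance between its two sides around the short arc. A band of width less than $3q$ leaves each of its polygons in a definite normal direction. A band of width $1$ joins adjacent faces of a cell. Three faces of a tetrahedron, or seven faces of a dodecahedron, are reducible when they are connected by such bands: push them across the cell.

The corners of a region form a path of lattice edges. The angle of this path at the end of a band is $60^\circ$ times the number of block boundaries that the band crosses. In a disk region with two corners, or \textit{bigon}, the path backtracks. At each corner, the two bands then leave in the same normal direction, and they have the same width, which is less than $x$. In a disk region with three corners, or \textit{triangle}, the path bounds a lattice triangle. At each corner both bands leave toward that lattice triangle. We measure the coordinates $x,y,z$ of the three corners in that direction, so the widths are $x+y$, $y+z$, and $z+x$.

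\textbf{Step 2: Weights.} We assign each corner a weight $\varepsilon\geq0$. Bigon corners get $0$. In regions other than bigons, triangles, and collars, every corner gets $\frac12$.

Divide displacements in the cusp by $\mu$, and orient each collar so that its total displacement has nonnegative real part. Call a corner \textit{forward} or \textit{backward} according to the sign of its real part. Start with weight $0$ on forward meridional corners and $\frac12$ on the others. Then add $\frac12$ to each corner for each backward neighbor in the collar. The sum of $1-\varepsilon$ over a collar is at least the real part of its displacement. Call a collar corner of weight $0$ \textit{straight}. Both angles at a straight corner are at least $120^\circ$, so both of its bands have width greater than $q$.

A triangle corner \textit{claims} one of its two bands if the next corner of its polygon along that band is straight. Call the corner \textit{active} if it claims a band or has coordinate $\frac12$. A claimed band has width between $q$ and $2q$, so both of its coordinates in the triangle are at least $\frac32$. The angle at its other end is exactly $120^\circ$, so only one corner there is meridional. Thus no band is claimed twice.

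If a triangle has at most two active corners, give each of them $\frac12$, and share what is left of a total of $1$ equally among the others. If it has three active corners, there are two possibilities. Either every corner claims exactly one band, or all three coordinates are $\frac12$. In the second case we call the triangle and its corners \textit{full}; the three polygons are then the faces at a vertex of a cell. In both cases give each corner $\frac13$, with one exception. For $m=5$, call a polygon \textit{central} in a cell if bands of width $1$ join it to all five neighboring faces of that cell. If exactly one polygon of a full triangle is central in its cell, give that corner $\frac12$ and the other two $\frac14$.

Every region $R$ now satisfies $\sum(1-\varepsilon)\geq2\chi(R)$, and the collars have total excess at least $n'|\varphi(S)|$. There are twice as many corners as bands. Computing the Euler characteristic gives
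\begin{equation}
\label{eq:GB}
n'\bigl(|\varphi(S)|+2\chi(S)\bigr)\le\sum_{Q}\bigl(2-\varepsilon(Q)\bigr),
\end{equation}
where $\varepsilon(Q)$ is the total weight of the corners of the polygon $Q$. We will show that $\varepsilon(Q)\geq2$ for every good $Q$. The right side of \eqref{eq:GB} is then at most $2C\delta n'$, and letting $\delta\to0$ finishes the proof.

\textbf{Step 3: Runs.} Call a corner \textit{marked} if it is full or has weight at least $\frac12$. The marked corners divide the sides of $Q$ into \textit{runs}.

Suppose a run contains a straight corner. A neighbor of this corner in $Q$ is not a bigon corner. If it is neither straight nor marked, then it lies in a triangle with three claims. In that case its other band is claimed by another polygon. So the following corner of $Q$ is a non-meridional collar corner, which is marked. By Lemma \ref{lem:run}, the run has at most $(q+3)/2+2<q$ sides.

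We call any other run a \textit{chain}. Its interior corners are bigon corners or inactive triangle corners. So all its bands leave $Q$ in the same normal direction, and $x\neq\frac12$ at its interior corners. A chain therefore has at most $q$ sides. If it has $q$ sides, it is a whole edge of the adjacent cell.

Hence $Q$ has at least $m$ marked corners. No corner is at a vertex of both adjacent cells. So if there are exactly $m$ marked corners, the runs are chains forming the $m$ edges of $Q$ in a single cell $\Pi$.

\textbf{Step 4: The case $m=3$.} A good polygon has no full corners. So we may assume that $Q$ has exactly three marked corners, and we need an additional $\frac12$.

Suppose first that another polygon claims a band at an interior corner of a chain. This band leads to a marked corner $v$ of $Q$, which meets a straight corner at an angle of $120^\circ$. Both bands at $v$ leave toward $\Pi$ and have width less than $2q$. So the collar path turns the same way at both ends of $v$, by at least $60^\circ$ each time. The other neighbor of $v$ in the collar is then backward, and $v$ has weight at least $1$, as needed.

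Otherwise, every triangle corner inside a chain has weight at least $\frac14$, unless the other two coordinates of its triangle are both $\frac12$. Call a chain \textit{poor} if all its interior corners have weight $0$. It suffices to show that at most one chain is poor.

The width is constant along a poor chain. It is less than $x$ at a bigon and equals $x+\frac12$ at a triangle. Since $x=\frac32$ occurs, the width is $1$ or $2$. Let $Q'$ be the other face of $\Pi$ along the chain, and let $\Pi'$ be the cell beyond $Q'$. If the width is $1$, the chain joins $Q$ to $Q'$. If the width is $2$, the chain has one triangle, and it joins $Q$ to two faces of $\Pi'$ that are connected by a band of width $1$. Pushing these across $\Pi'$ replaces them by $Q'$ and the fourth face. This keeps the number of polygons and joins $Q$ to $Q'$.

If two chains were poor, their cells $\Pi'$ would be distinct and not adjacent. We could therefore perform both moves, and obtain three connected faces of $\Pi$. So $Q$ would lie in a reducible union of at most five polygons, and would not be good.

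\textbf{Step 5: The case $m=5$.} Suppose first that no full corner of $Q$ has weight $\frac14$. We are done if $Q$ has at least six marked corners, or five of which at most three are full. Otherwise every run ends at a full corner, so $Q$ is central. Two central polygons at one full triangle give seven connected faces. So all five marked corners of $Q$ have weight at least $\frac12$.

Now suppose that $Q$ has a full corner of weight $\frac14$ in a cell $\Pi$. Then $Q$ is next to a central face of $\Pi$. A full corner of $Q$ at a vertex of $\Pi$ off that face would give seven connected faces. So $Q$ has at most two full corners in $\Pi$. If it has none in its other cell, then $\varepsilon(Q)\geq2\cdot\frac14+3\cdot\frac12=2$.

If it does have one there, then it has at least six marked corners by Step 3. A run between two full corners is a chain, so both its ends belong to the same cell. Hence at least two marked corners are not full, and $\varepsilon(Q)\geq4\cdot\frac14+2\cdot\frac12=2$.
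\end{proof}

\subsection{The Case $p\equiv\pm1$}
Lemma \ref{lem:run} fails here, so we return to the function $f$.

\begin{thm}
\label{thm:torus}
Only finitely many of the orbifolds with $p\equiv\pm1\pmod q$ are covered by alternating knot complements.
\end{thm}

Suppose there is an infinite sequence of distinct such orbifolds, so that $q\to\infty$. We suppress the index, pass to subsequences freely, and write $o(1)$ for quantities tending to zero uniformly along the sequence.

Put a point of $F$ at $0$. The group $\Gamma$ is generated by the group of $T_1$, that is, by $P$ and an involution exchanging $0$ and $\infty$. So $z\mapsto-z$ normalizes $\Gamma$. Adjoining it gives a discrete group $\Gamma^+$ that preserves $\cH$ and contains the rotations of order $6$ about the short arcs.

Of any $q$ consecutive sides of a polygon, either exactly one wraps or exactly one does not. Hence the rotation of the polygon through $q$ sides has the form $g^qr$. Here $g\in\Gamma^+$ is the step along a side of the common kind, and $r$ is a rotation by $\pm60^\circ$ about a short arc. We choose coordinates so that
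\[
F=\lambda\Z[\omega],\qquad g(z)=\lambda-1/z,\qquad r(z)=\eta^2z,\qquad \eta=e^{\pm i\pi/6},
\]
where $|\lambda|=\ell$. Write $\lambda=t+t^{-1}$ and $U_j=(t^j-t^{-j})/(t-t^{-1})$. Any solution of \eqref{eq:helix} satisfies $\xi_j=U_j\xi_1-U_{j-1}\xi_0$. In particular, if $A$ is the ball at $\infty$, then $L(A,g^jA)=|U_j|$.

\begin{lemma}
\label{lem:limit}
Up to sign, $\lambda\to2$.
\end{lemma}

\begin{proof}
We may assume that $\lambda$ converges, to a limit of modulus at most $2$. The trace of $g^qr$ is $\eta U_{q+1}-\eta^{-1}U_{q-1}$, and it is bounded. If the limit were not real, we could take $|t|$ bounded above $1$. The coefficient $(\eta t-\eta^{-1}t^{-1})/(t-t^{-1})$ of $t^q$ would have a nonzero limit, and the trace would be unbounded.

If the limit were in $(-2,2)$, then eventually $|U_j|<1$ for some fixed $j\geq2$. This forces $U_j=0$. But then $\lambda$ takes finitely many values, and it determines $\Gamma^+$.
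\end{proof}

Call a pair of horoballs \textit{close} if they are tangent, or if they are adjacent full-sized balls in the view from a third. Close pairs have $L=1$ or $L=\ell$. In any view, the balls close to the ball at $\infty$ lie at the lattice points, or within $o(1)$ of the points at distance $\frac12$ from a lattice point along an edge.

\begin{lemma}
\label{lem:gap}
Far enough along the sequence, every pair of distinct horoballs that is not close has $L\geq2.2$.
\end{lemma}

\begin{proof}
Let $A,C$ be such a pair with $L=L(A,C)$ least, and suppose $L<2.2$. Use the view from $A$, and let $B$ be full-sized. If $B$ and $C$ were close, the view from $B$ would give $L\geq\sqrt3\,\ell$ or $L\geq\ell^2-1$. So $L(B,C)\geq L$, and $|z_B-z_C|\geq1$ by \eqref{eq:dist}. Let $u$ be the center of a lattice triangle containing $z_C$.

Suppose $z_C=u$. The disks of the balls close to $A$ miss $u$, and all other disks have radius at most $1/L$. So the midpoint of the geodesic $AC$ is strictly nearer to $A$ and $C$ than to any other horoball, and the points above it are strictly nearest to $A$. The same holds in the view from $C$. The leg covered by this geodesic therefore ends at a dihedral vertex or returns to the cusp. But it ends at a vertex $(2,3,m)$.

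So $z_C\neq u$. Let $\rho\in P$ be a rotation about $u$. No three horoballs are mutually tangent, since $\ell>1$. Hence
\[
\sqrt3\,|z_C-u|\,L^2=L(C,\rho C)\geq\min(\ell,L),
\]
which gives $|z_C-u|>0.23$. From an equilateral triangle of side $2$, remove the open unit disks about the vertices and the open disk of radius $0.23$ about the center. Every remaining point is within $0.37$ of the midpoint of a side. After applying an element of $\Gamma^+$, we may thus assume that $|z_C-1|\le0.37+o(1)$. Then
\[
L(C,gC)=L^2\,|z_C^2-\lambda z_C+1|\le(2.2\cdot0.37)^2+o(1)<1.
\]
So $g$ fixes $C$, and $\lambda^2\in\{0,1,2,3,4\}$. This contradicts $|\lambda|<2$ and $\lambda\to2$.
\end{proof}

Call a crossing \textit{short} if its over-strand is tangent to its under-strands, and \textit{long} otherwise. The crossings in a twist region are all of the same kind. Consider a short twist region $A_0,\dots,A_{k+1}$, and let $\lambda'$ be its constant in \eqref{eq:helix}. The ratio $(\lambda'/\lambda)^2$ is a sixth root of unity. From here on, $U_j$ refers to $\lambda'$. In the view from $A_0$, put $A_1$ at $0$ and $A_{-1}$ at $\lambda'$. Then $A_j$ has center $z_j=U_{j-1}/U_j$ and its disk has radius $1/|U_j|$.

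\begin{lemma}
\label{lem:disks}
For $1\le j\le k+1$, we have $U_j\ne0$, and the disk of $A_j$ lies within $o(1)$ of $\D(0,1)\cup\D(\lambda'/2,\,0.92)$.
\end{lemma}

\begin{proof}
This is clear for $j\le2$. Suppose the limit of $\lambda'$ is not real. At the limit, $|U_{j+1}|\geq2|U_j|-|U_{j-1}|$, so $|U_j|\geq|U_{j-1}|+1$ by induction. Thus the limiting disks lie in $\D(0,1)$. Near a non-real parameter the disks vary continuously, uniformly in $j$, so the claim follows.

Now suppose $\lambda'\to2$. No $U_j$ with $j\geq1$ vanishes, since otherwise the shift $A_i\mapsto A_{i+2}$ would be a nontrivial torsion element of $\Gamma_K$. The identity $z_j^2-\lambda'z_j+1=U_j^{-2}$ gives
\[
|z_j-1|=1/|U_j|+o(1).
\]
Also $U_{j-1}=z_jU_j$ and $U_{j+1}=(\lambda'-z_j)U_j$.

If $A_j$ were tangent to $A_0$ for some $j\geq2$, then $z_j$ would be $0$ or $\lambda'$, and one of $U_{j\pm1}$ would vanish. If $A_j$ were close to $A_0$ with $|U_j|=\ell$ for some $j\geq3$, then $z_j$ would be within $o(1)$ of $\frac12$ or $\frac32$. One of $|U_{j\pm1}|$ would be $1+o(1)$, and hence equal to $1$ by Lemma \ref{lem:gap}. We have just excluded this. So $|U_j|\geq2.2$ for all $j\geq3$, and the disk of $A_j$ is within $2/2.2+o(1)$ of $\lambda'/2$.
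\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $\mathcal E$ consist of the over-strands of the long crossings, together with the arcs $A_0$ and $A_{k+1}$ of all short twist regions. Fix $o\in\h^3$, and let $A\in\mathcal E$ maximize $f$ on $\mathcal E$.

\textbf{Case 1: The crossing of $A$ is long.} Let $B$ be one of its under-strands. Either $B\in\mathcal E$, or $B$ is an over-strand in a short twist region. In the second case $B$ is the first or last over-strand, because one of its ends is at a long crossing. Say $B=A_1$. Then $\xi_1=(U_k\xi_0+\xi_{k+1})/U_{k+1}$, so Lemma \ref{lem:disks} gives
\[
f(B)\le\frac{|U_k|+1}{|U_{k+1}|}\,f(A)\le(1.92+o(1))\,f(A).
\]
Lemma \ref{lem:gap} gives $L(A,B)\geq\ell$. Now \eqref{eq:convex} yields $\ell^2\le3.84+o(1)$, contradicting $\ell\to2$.

\textbf{Case 2: The crossing of $A$ is short.} Then $A=A_0$ for some short twist region $A_0,\dots,A_{k+1}$. By maximality of this region, $A_1$ is not an under-strand at the crossing of $A$. So $A$ is the first or last over-strand of its own twist region, which we write as $B_0,\ B_1=A,\ B_2,\dots,B_{k'+1}$.

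Use the view from $A$, with $A_1$ at $0$. The centers $b_0,b_2$ of $B_0,B_2$ are the ends of a meridional lattice edge that does not contain $0$. Let $v'$ be its midpoint. The arcs $A_{k+1}$, $B_0$, and $B_{k'+1}$ belong to $\mathcal E$, so their three disks contain the projection of $o$. Pass to the limit, where the lattice has side $2$. By Lemma \ref{lem:disks}, the sets
\[
\D(0,1)\cup\D(v,0.92),\qquad \D(b_0,1),\qquad \D(b_2,1)\cup\D(v',0.92)
\]
have a common point. Here $v$ is the midpoint of a meridional edge at $0$.

The last two sets meet only inside $\D(v',0.92)$. This disk misses $\D(v,0.92)$, because $v-v'$ is a nonzero lattice vector. So the common point lies in $\D(0,1)\cap\D(b_0,1)$. It is then the midpoint of a lattice edge at $0$, and is at distance at least $1$ from $v'$. This is a contradiction.
\end{proof}

\section{Commensurability of alternating knot complements}
\label{sec:comm}

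\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K$ be a hyperbolic alternating knot with hidden symmetries, other than the figure-eight knot. By Proposition \ref{prop:cat}, Lemma \ref{lem:theta}, and Theorems \ref{thm:three} and \ref{thm:general}, its complement covers an orbifold $\cO$ of one of the following kinds.
\begin{enumerate}
\item The orbifold $\cO'$ is spherical and not Seifert fibered.
\item There are three tangles, with corner orders $2,3,3$ or $2,3,5$, and $|e|\le6$.
\item There are two tangles, and $q\le7$.
\item There are two tangles, and $p\equiv\pm1\pmod q$.
\end{enumerate}
There are finitely many $\cO'$ of the first three kinds, and each arises from finitely many $\cO$. By Theorem \ref{thm:torus}, only finitely many orbifolds of the fourth kind occur. By Mostow--Prasad rigidity, each $\cO$ determines one commensurability class.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main1}]
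We have shown that the groups of alternating knots with hidden symmetries lie, up to conjugacy, in finitely many lattices. In each lattice the translation lengths of loxodromic elements are bounded away from zero. The invariant trace field is a number field that depends only on the commensurability class \cite{NeRe}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main2}]
Outside the classes of Theorem \ref{thm:main}, $M$ has no hidden symmetries. So $\Gamma_K$ is normal in every orientation-preserving lattice containing it. By \cite{BBCW1}, the class of $M$ contains at most three knot complements.
\end{proof}

\begin{remark}
The first three kinds of orbifold above form an explicit finite list. The bound on $q$ for the fourth kind comes from a limiting argument, and we have not computed it. The constants in Corollary \ref{cor:main1} are therefore not explicit.
\end{remark}

\end{document}
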